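# Cyclic sieving and rational noncrossing parking functions beyond type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bodnar and Rhoades proved cyclic sieving for rational noncrossing partitions of the symmetric group and identified the corresponding parking space. We extend these theorems to every irreducible Weyl group, for all but finitely many parameters b coprime to the Coxeter number h. We also extend them to every irreducible finite Coxeter group when b ≡ ±1 (mod h). The first step is a uniform proof of the Intermediate and Generic Strong Parking Conjectures of Armstrong–Reiner–Rhoades and Rhoades, for every Fuss parameter and every well-generated reflection group.

## 1. Introduction

Let W be an irreducible well-generated complex reflection group, for example a finite Coxeter group. It acts on V = ℂⁿ with degrees d₁ ≤ … ≤ dₙ = h. Write μ_k for the group of k-th roots of unity, and put

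$$\mathrm{Cat}_b(W;q)=\prod_{i=1}^n\frac{1-q^{\,b+d_i-1}}{1-q^{d_i}}.$$

A *parking map of degree* b ≥ 2 is a W-equivariant homogeneous polynomial map Θ: V → V of degree b such that Θ⁻¹(0) = {0} and all zeros of Θ − id are nondegenerate. These conditions are Zariski open. The fixed set V^Θ is a finite W × μ_{b−1}-set, where μ_{b−1} acts by scalars.

### Previous results

**Type A.** For coprime a < b, Bodnar and Rhoades [BR] proved that rotation of the rational noncrossing partitions NC(a,b) of [ARW] exhibits cyclic sieving with Cat_b(S_a;q). They proved a homogeneous version and identified their parking functions with V^Θ. Bodnar [Bo] extended the sieving and the character formula to all coprime pairs. The closing section of [BR] notes the type B numerology and asks for an extension to other reflection groups.

**Fuss parameters b = mh+1.** Noncrossing parking functions were defined in [ARR, R1] and conjectured to be isomorphic to V^Θ.

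- Rhoades [R1, R2] proved this in types A, B, D and I.
- Stack [St] obtained case-by-case results for complex groups.
- The W-character is known in all real types [DJ].
- Cyclic sieving for the underlying partitions is known case by case [BeR, KM]. See [KS] for positive partitions.

To our knowledge the conjecture had no uniform proof and was open in, for example, types E₇ and E₈.

**General b.** Galashin, Lam, Trinh and Williams [GLTW] constructed noncrossing objects with the correct cardinalities. Defant and Williams [DW] gave reflection subword models type by type, some of them signed. We know of no rotation of order b−1 on these objects. Stack and Williams [SW] list even the construction of a suitable W-action as future work.

### New results

**Theorem 1.** For every irreducible well-generated W and every m ≥ 1, there are an explicit parking map Θ of degree mh+1 and an explicit W × μ_{mh}-equivariant bijection from V^Θ to the set Park(W,mh+1) of Fuss noncrossing parking functions. For every other parking map of this degree, V^Θ is also isomorphic to Park(W,mh+1).

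**Theorem 2.** Let W be an irreducible finite Coxeter group and let b ≥ 2 be coprime to h. Assume that either

1. W is a Weyl group and b > nh, or
2. b ≡ ±1 (mod h).

Then the W × μ_{b−1}-set Park(W,b) and its orbit set NC(W,b) = Park(W,b)/W, constructed in Sections 2, 5 and 6, have the following properties.

- **(a)** Every subgroup H ≤ W × μ_{b−1} fixes exactly b^{dim V^H} elements of Park(W,b).
- **(b)** Parking maps of degree b exist, and Park(W,b) ≅ V^Θ for each of them.
- **(c)** Each ξ ∈ μ_{b−1} fixes exactly Cat_b(W;ξ) elements of NC(W,b).
- **(d)** If b > h, each ξ ∈ μ_{b−1} fixes exactly Cat_{b−h}(W;ξ) homogeneous elements of NC(W,b).

Parts (a)–(d) extend Theorems 6.3, 6.4, 5.3 and 5.4 of [BR], respectively. In type A our sets are equivariantly isomorphic to those of [BR]. For b = mh+1 they are exactly the sets of Armstrong [Ar] and Rhoades [R1].

**What is not proved.** For b ≢ ±1 (mod h) we do not treat b ≤ nh or noncrystallographic groups. In type A, those small parameters are covered by [BR, Bo] but not by our method.

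**Method.** Theorem 1 comes from lifting a vector field through the Lyashko–Looijenga map. Approaching the conjecture through Bessis's geometry was proposed by Gordon and Ripoll; see [Do2]. We then prove an interpolation theorem that transfers fixed point counts from Fuss parameters to rational ones. We apply it to stability conditions whose central charge is a Galois conjugate of the projection to the Coxeter plane.

## 2. Words and block systems

Put ω = e^{2πi/h}. Fix a Coxeter element c with a regular eigenvector z₀ of eigenvalue ω⁻¹. Let rk denote reflection length, and let NC = [1,c] in absolute order. A product w₁⋯w_k is *noncrossing* if it lies in NC and its rank is the sum of the ranks of its factors. Write W_w for the pointwise stabilizer of V^w.

### Words

A *word* is a function θ ↦ w_θ from ℝ to NC such that:

- w_θ = 1 outside a locally finite set, the *support*;
- w_{θ+1/h} = c⁻¹w_θc;
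- for θ outside the support, the product w(θ,θ+1/h) is noncrossing.

Here w(θ,θ′) is the product of the letters in (θ,θ′), taken from left to right. Put π_θ = c·w(θ,θ+1/h)⁻¹. If c = πw₁⋯w_k, then

$$c=(w_1^{-1}\pi w_1)\,w_2\cdots w_k\,(c^{-1}w_1c).$$

So the third condition need only be checked for one θ, and moving θ past a letter w replaces π_θ by w⁻¹π_θw. The word is *homogeneous* if π_θ = 1.

A *labelling* of a word is a family of cosets C_θ ∈ W/W_{π_θ}, for θ outside the support, satisfying

$$C_{\theta'}=C_\theta\, w(\theta,\theta')\qquad(\theta<\theta').$$

Any one coset can be chosen freely and determines the rest. Since C_{θ+1/h} = C_θc, labelled words have period 1. Thus W × S¹ acts on labelled words by

$$(v,e^{2\pi i t})\cdot(w_\theta,C_\theta)=(w_{\theta-t},\,vC_{\theta-t}).$$

A word supported in (1/mh)ℤ is the same as a noncrossing factorization c = πw₁⋯w_m, or equivalently an m-element multichain in NC. Translation by 1/mh sends (w₁,…,w_m) to (cw_mc⁻¹,w₁,…,w_{m−1}), which is Armstrong's rotation. The labelled words supported in (1/mh)ℤ form the set **Park(W,mh+1)** of [ARR, R1].

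### Block systems

A *block system* for (W,b) is a set 𝔅 with commuting permutations F and R satisfying F^h = R^{b−1}. Each block β has a *weight* w(β) ∈ NC∖{1} and a *support* I(β) = (l_β,r_β), a nonempty bounded open interval. We require

$$I(F\beta)=I(\beta)+\tfrac1h,\quad w(F\beta)=c^{-1}w(\beta)c,\qquad I(R\beta)=I(\beta)+\tfrac1{b-1},\quad w(R\beta)=w(\beta).$$

All endpoints must lie in a lattice εℤ containing 1/h and 1/(b−1). Each bounded set must meet the supports of only finitely many blocks.

Define **NC(𝔅)** to consist of the F-invariant sets of blocks with disjoint supports such that placing each w(β) at the midpoint of I(β) gives a word. An element of **Park(𝔅)** is such a set together with a labelling of its word.

The group W acts on labellings, with orbit set NC(𝔅). The generator e^{2πi/(b−1)} of μ_{b−1} acts by R on blocks and by translation on labellings. This is well defined because R^{b−1} = F^h.

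### Two conditions

For g dividing gcd(b−1,h), let NC_g be the set of elements of NC commuting with c^{h/g}. Let A_g be the ℚ-algebra with basis NC_g in which u·v = uv if this product is noncrossing, and u·v = 0 otherwise. It is associative and graded by rank, and its positive part is nilpotent. The element

$$\zeta_g=\sum_{w\in NC_g}w$$

is central, since uζ_g and ζ_gu both equal the sum of all w ≥ u in NC_g. For x ∈ ℚ the binomial series defines ζ_g^x, which is polynomial in x.

The permutation κ_g = F^{h/g}R^{−(b−1)/g} preserves supports, and the blocks it fixes have weights in NC_g. For x ≤ y in εℤ, define

$$G(x,y)=\sum w(\beta_1)\cdots w(\beta_k)\in A_g .$$

The sum is over all sets of κ_g-fixed blocks with disjoint supports in [x,y], listed from left to right. The empty set contributes 1. Put G(x,y) = 0 for y < x. The two conditions are:

- **(Z)** For every g dividing gcd(b−1,h) and all large integers m, we have G(0,(m+1)/(b−1)) = G(0,m/(b−1))·ζ_g.
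- **(S)** Either every support has length ε, or |I(β)| ≤ rk w(β)/(nh) for every β.

## 3. Proof of Theorem 1

**Lemma 3.** If Θ is a parking map of degree b and H ≤ W × μ_{b−1}, then H fixes b^{dim V^H} points of V^Θ.

*Proof.* The map Θ commutes with H, so it preserves V^H. On V^H the equations Θ(x) = x have only nondegenerate solutions, and none at infinity. Apply Bézout's theorem. ∎

By Burnside's theorem on marks, these numbers determine a finite W × μ_{b−1}-set up to isomorphism. So it suffices to construct one Θ and one bijection.

### 3.1 Bessis's theorem

Choose basic invariants f₁,…,fₙ with fₙ(z₀) = 1. Then f_i(z₀) = 0 for i < n. The discriminant Δ(f₁,…,fₙ) may be taken monic of degree n in fₙ. Let U(x) ∈ Symⁿℂ be the multiset of roots u of

$$\Delta\big(f_1(x),\dots,f_{n-1}(x),f_n(x)+u\big).$$

Then U is W-invariant and U(λx) = λ^hU(x).

The curve {y : f_i(y) = f_i(x) for i < n} is a W-cover of the line with coordinate u = fₙ(y) − fₙ(x), branched over U(x). The inverse function theorem at z₀ gives, for large |s|, a unique branch y_x(s) over u = s^h with y_x(s)/s → z₀. By uniqueness,

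$$y_x(\omega s)=c^{-1}y_x(s),\qquad y_{\lambda x}(\lambda s)=\lambda y_x(s),\qquad y_{vx}=y_x\quad(v\in W).\tag{1}$$

Use y_x(s) with s ≫ 0 as base point. Define the monodromy of a loop to be the element of W taking the end of its lift to the start. A large counterclockwise circle then has monodromy c.

We use the following results of Bessis [Be, §§5–8]. See [Do1] for an exposition, which also explains that they now have case-free proofs for real groups.

**(B1)** The map V/W → Symⁿℂ induced by U is finite, and is étale over multisets of n distinct points.

**(B2)** Fix distinct points u₀,…,u_r and a distinguished system of disjoint paths to them from the base point. Number the paths so that the monodromies v_j of the corresponding counterclockwise loops satisfy c = v₀⋯v_r. Then x ↦ (v₀,…,v_r) is a bijection from the W-orbits with U(x) supported in {u₀,…,u_r} onto the noncrossing factorizations of c into r+1 factors, trivial factors allowed. The lift of the j-th path ends at a point with stabilizer W_{v_j}.

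Bessis uses centered multisets and one particular system of paths. The version above follows by translation and Hurwitz moves.

### 3.2 The parking map

For a polynomial χ with χ(0) = 0, consider the vector field

$$X_\chi=h\sum_{i=1}^n\chi(u_i)\,\frac{\partial}{\partial u_i}.$$

It descends to Symⁿℂ and is tangent to the hypersurface Σ defined by ∏u_i·∏_{i<j}(u_i−u_j)² = 0. By (B1), the map U: V → Symⁿℂ is finite and is étale over the complement of Σ. Hence X_χ has a unique rational lift Y_χ to V, and this lift is W-invariant.

At a general point of any component of U⁻¹(Σ), there are local coordinates in which U = (x₁^k,x₂,…,xₙ) and Σ is the first coordinate hyperplane. A vector field tangent to Σ lifts holomorphically there. So Y_χ is regular in codimension one, and is therefore a polynomial map V → V.

For χ = u, the lift is the identity map. Define

$$\Theta=Y_{u^{m+1}}.$$

It is W-equivariant and homogeneous of degree mh+1. This choice is suggested by the powers of the Euler field in the Frobenius structure of Saito and Dubrovin on V/W.

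The flow of X_χ moves each point of a multiset by the flow of hχ(u)∂/∂u. Since U has finite fibres, a trajectory of Y_χ is constant exactly when its image is constant. Thus Y_χ(x) = 0 if and only if χ vanishes on U(x). It follows that Θ⁻¹(0) = U⁻¹({0,…,0}). This set is finite and stable under scaling, so it is {0}. It also follows that

$$V^\Theta=\{x:\ U(x)\text{ is supported in }\{0\}\cup\mu_m\}.\tag{2}$$

It remains to prove nondegeneracy. Take χ = u^{m+1} − u and x ∈ V^Θ. The derivatives of χ at its zeros are the nonzero integers −1 and m. A holomorphic vector field in one variable is linearizable at a simple zero. So the flow of hχ(u)∂/∂u along imaginary time is 2π-periodic near each zero.

The time-2πi map of Y_χ is therefore a germ of an automorphism at x that preserves U. Such germs form a finite group, because U is finite. Hence the imaginary-time flow of Y_χ defines a circle action on the germ (V,x). Averaging linearizes this action. An isolated zero of a linear vector field is nondegenerate, so Θ is a parking map.

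### 3.3 The bijection

Let x ∈ V^Θ. By (2), y_x extends to the s-plane slit along the segments from 0 to the points of μ_{mh}. For θ ∈ (1/mh)ℤ, define w_θ ∈ W by comparing the two sides of the slit:

$$y_x\big(re^{2\pi i(\theta-0)}\big)=w_\theta\; y_x\big(re^{2\pi i(\theta+0)}\big),\qquad 0<r<1.$$

For all other θ, put w_θ = 1 and

$$\eta_\theta=\lim_{r\to0}y_x(re^{2\pi i\theta})\in Wx,\qquad C_\theta=\{v\in W: v\eta_\theta=x\}.$$

By (1), w_{θ+1/h} = c⁻¹w_θc.

Apply (B2) to the points 0, e^{2πi/m},…,e^{2πim/m}. Use paths that run counterclockwise along a large circle and then radially inward, with the path to 0 at a small positive argument. Their monodromies are π_{0+}, w_{1/mh},…,w_{m/mh}. Thus x ↦ (w_θ) is a bijection from V^Θ/W to the words supported in (1/mh)ℤ. Moreover η_{0+} has stabilizer W_{π_{0+}}.

Since η_θ = w(θ,θ′)η_{θ′}, the cosets C_θ define a labelling. As x runs over its W-orbit, each labelling occurs exactly once. Equivariance under W × μ_{mh} follows from (1). This proves Theorem 1. ∎

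## 4. Interpolation

**Theorem 4.** Let 𝔅 be a block system for (W,b) satisfying (Z) and (S). Then every H ≤ W × μ_{b−1} fixes exactly b^{dim V^H} elements of Park(𝔅).

*Proof.* Let μ_d be the image of H in μ_{b−1}. Put g = gcd(d,h), e = lcm(d,h) and p = 1/e. Choose integers i,j with i/h + j/d = p. Write A = A_g and ζ = ζ_g, and let ψ be the automorphism y ↦ c^{−i}yc^i of A.

The permutations F and R^{(b−1)/d} generate the same group as κ_g and γ = F^iR^{j(b−1)/d}, because ie/h + je/d = 1. The element γ translates supports by p and applies ψ to weights. For the same reason, a word is μ_d-invariant exactly when its letters lie in NC_g and satisfy w_{θ+p} = ψ(w_θ).

**Step 1: a twisted trace.** For y ∈ NC_g, place the letter ψ^k(y) at kp for each k ∈ ℤ. Let T(y) be the number of H-fixed labellings of the result, or 0 if the result is not a word. Extend T linearly to A. This functional depends on H ≤ W × μ_d but not on b. It vanishes in ranks greater than nhp, because a period of length 1/h contains 1/(hp) letters of equal rank.

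Suppose a function satisfies w_{θ+p} = ψ(w_θ) and has letters y₁,…,y_k ∈ NC_g in an interval (θ,θ+p), where θ is outside the support. If it is a word, then y = y₁⋯y_k is a noncrossing product. When this product is noncrossing, y determines whether the function is a word, and it determines π_θ and every w(θ,θ+tp) for integers t ≥ 0. A labelling is H-fixed exactly when

$$vC_\theta=C_{\theta+t/d}\quad\text{for all }(v,e^{2\pi it/d})\in H.$$

These conditions on C_θ depend only on y. So in all cases the number of H-fixed labellings is T(y₁⋯y_k), with the product taken in A.

Apply this to the letters …,x,y,ψ(x),ψ(y),… with two choices of interval. By linearity we obtain

$$T(xy)=T\big(y\,\psi(x)\big)\qquad(x,y\in A).\tag{3}$$

For a positive integer x, the number of H-fixed labelled words supported in (1/ex)ℤ is T(ζ^x). Theorem 1 and Lemma 3 give

$$T(\zeta^x)=(ex+1)^{\dim V^H}.\tag{4}$$

Both sides are polynomials in x, so (4) holds for all x ∈ ℚ.

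**Step 2: transfer elements.** There is a unique family P(x,y) ∈ A, for x,y ∈ εℤ, with constant terms 1 and with

$$P(x,y)P(y,z)=P(x,z),\qquad P(y-\varepsilon,y)=1+\sum_{r_\beta=y}P(y-\varepsilon,l_\beta)\,w(\beta).$$

Here and below β runs over κ_g-fixed blocks. Indeed, the second equation determines each graded component of P(y−ε,y) from components of smaller rank. Put δ = 1/(b−1). Uniqueness gives

$$P(x+p,y+p)=\psi(P(x,y)),\qquad P(x+\delta,y+\delta)=P(x,y).$$

We claim that

$$|\mathrm{Park}(\mathfrak B)^H|=T(P(0,p))\qquad\text{and}\qquad P(0,\delta)=\zeta.\tag{5}$$

Sort the γ-invariant configurations according to the block, if any, whose support contains 0. Step 1 gives

$$|\mathrm{Park}(\mathfrak B)^H|=T(G(0,p))+\sum_{0\in I(\beta)}T\big(w(\beta)\,G(r_\beta,l_\beta+p)\big).\tag{6}$$

If all supports have length ε, the last sum is empty and G(x,y) = P(x,y) for x ≤ y. Then (5) follows from (Z).

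Otherwise put λ = 1/(nh). We show that for each x there is L_x ∈ A, with constant term 1, such that

$$G(x,y)\text{ and }L_xP(x,y)\text{ agree in rank }k\text{ whenever }y-x\ge\lambda k.\tag{7}$$

For any choice of L_x, the difference D(y) = G(x,y) − L_xP(x,y) satisfies

$$D(y)=D(y-\varepsilon)+\sum_{r_\beta=y}D(l_\beta)\,w(\beta)\qquad(y>x).$$

Statement (7) holds for k = 0. Suppose it holds in ranks below k. If y − x ≥ λk, then (S) gives l_β − x ≥ λ(k − rk w(β)), so the sum has no component of rank k. Thus the rank k component of D(y) is constant for y ≥ x + λk. Choose the rank k component of L_x to make that constant zero. This proves (7).

In particular G(0,mδ) = L₀P(0,δ)^m for large m. So (Z) gives P(0,δ) = ζ.

Next take x ≪ 0 ≪ y and substitute (7) into

$$G(x,y)=G(x,0)G(0,y)+\sum_{0\in I(\beta)}G(x,l_\beta)\,w(\beta)\,G(r_\beta,y).$$

Cancelling units on both sides gives

$$1=L_0+\sum_{0\in I(\beta)}P(0,l_\beta)\,w(\beta)\,L_{r_\beta}P(r_\beta,0).\tag{8}$$

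Recall that T vanishes in ranks above p/λ. If k + rk w(β) ≤ p/λ, then (S) gives l_β + p − r_β ≥ λk. Hence (7) lets us replace each G(x,y) in (6) by L_xP(x,y). Also

$$P(r_\beta,l_\beta+p)=P(r_\beta,0)\,P(0,p)\,\psi(P(0,l_\beta)).$$

Use (3) to move the last factor to the front, and then use (8). The right side of (6) becomes T(P(0,p)), which proves (5).

**Step 3: removing the twist.** Put x = p/δ = (b−1)/e and y = P(0,p)ζ^{−x}. Choose M > 0 with ψ^M = 1 and Mx ∈ ℤ. Since ζ is central and ψ-invariant,

$$y\,\psi(y)\cdots\psi^{M-1}(y)=P(0,Mp)\,\zeta^{-Mx}=1.$$

As in Hilbert's Theorem 90, set

$$a=\sum_{k=0}^{M-1}y\,\psi(y)\cdots\psi^{k-1}(y).$$

Its constant term is M, so a is a unit, and yψ(a) = a. By (3) and (4),

$$T(P(0,p))=T\big(\zeta^xa\,\psi(a^{-1})\big)=T(a^{-1}\zeta^xa)=T(\zeta^x)=b^{\dim V^H}.\qquad∎$$

## 5. The case b ≡ −1 (mod h)

Let W be real and let c = c₊c₋ be a bipartite Coxeter element. Put u_j = c^jc₊. Each u_j lies in NC and is a product of commuting reflections. We have u_{j+h} = u_j and c⁻¹u_jc = u_{j−2}.

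Take as blocks the pairs (j,x) with j ∈ ℤ and 1 ≠ x ≤ u_j. The weight is x and the support is (jε,(j+1)ε), where ε = 1/(h(b−1)). Put

$$R(j,x)=(j+h,\,x),\qquad F(j,x)=(j+b-1,\,c^{-1}xc).$$

The map F is well defined because b−1 ≡ −2 (mod h). Define Park(W,b) = Park(𝔅). Explicitly, NC(W,b) consists of the sequences (x₀,…,x_{b−2}) with x_j ≤ u_j whose product is noncrossing.

Condition (S) is clear. For (Z), list the reflections below u₀,…,u_{h−1} in turn. This is Steinberg's reflection order. By [ABW], every element of NC has a unique reduced reflection factorization that is increasing in this order. Equivalently, it has a unique noncrossing factorization x₀⋯x_{h−1} with x_j ≤ u_j.

Here g ≤ 2, so c^{h/g} commutes with each u_j. By uniqueness, the product lies in NC_g exactly when every x_j does. Hence G(0,m/(b−1)) = ζ_g^m, and (Z) holds.

## 6. Weyl groups and general b

### 6.1 Background

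Let 𝒟 be the bounded derived category of a finite-dimensional hereditary algebra of the Dynkin type of W. In types that are not simply laced, use a species. Let τ be the Auslander–Reiten translation, and let c be the Coxeter element of the algebra. Write Hom^• for the sum of the Hom spaces over all shifts. We use two sets of standard facts.

**(D1)** [IT, HK] The thick subcategories of 𝒟 are indexed by NC, written w ↦ 𝒟_w. The category 𝒟_w is generated by an exceptional sequence of length rk w whose reflections have product w. We have Hom^•(𝒟_v,𝒟_u) = 0 exactly when uv is noncrossing, and then these two subcategories generate 𝒟_{uv}. Also τ⁻¹𝒟_w = 𝒟_{c⁻¹wc}.

**(D2)** [Ha] Up to shift there are finitely many indecomposables, and all are exceptional. They satisfy τ^{−h}E ≅ E[2]. There is a function φ₀ from the indecomposables to (1/h)ℤ that vanishes at a chosen object E₀ and increases by 1/h along each arrow of the Auslander–Reiten quiver. It satisfies φ₀(τ⁻¹E) = φ₀(E) + 2/h and φ₀(E[1]) = φ₀(E) + 1.

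Nonisomorphisms between indecomposables are sums of composites of irreducible maps. Together with Serre duality, this gives

$$\operatorname{Hom}(E,E')\neq0\ \Longrightarrow\ 0\le\varphi_0(E')-\varphi_0(E)<1,\tag{9}$$

where the first inequality is strict unless E ≅ E′.

Projection to the Coxeter plane gives a homomorphism Z₁: K₀(𝒟) → ℂ with

$$Z_1(E)\in\mathbb R_{>0}\,e^{i\pi\varphi_0(E)},\qquad Z_1(\tau^{-1}E)=\omega Z_1(E),\qquad Z_1(E_0)=1.$$

The absolute values form the Perron–Frobenius eigenvector of the Dynkin diagram, which is what the mesh relations require. By (9), the pair (Z₁,φ₀) is a stability condition σ₀ in which every indecomposable is stable. It is the stability condition of Kajiura, Saito and Takahashi [KST], and it restricts to every 𝒟_w.

Since ω is a simple eigenvalue of the Coxeter transformation, Z₁ takes values in ℚ(ω). For b coprime to h, **let Z_b be its Galois conjugate under ω ↦ ω^b**. Then Z_b(τ⁻¹E) = ω^bZ_b(E). The charge Z_b is *regular*, meaning that it vanishes on no indecomposable. The ratio of Z_b(E) to its complex conjugate lies in μ_h, so arg Z_b(E) ∈ (π/h)ℤ.

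### 6.2 Stability conditions and their blocks

Recall from [Br] that a stability condition with charge Z consists of additive subcategories 𝒫(φ), for φ ∈ ℝ, whose objects are called *semistable of phase* φ. The axioms are:

- Z(E) ∈ ℝ_{>0}e^{iπφ} for nonzero E ∈ 𝒫(φ);
- 𝒫(φ+1) = 𝒫(φ)[1];
- Hom(𝒫(φ),𝒫(φ′)) = 0 for φ > φ′;
- every object has a Harder–Narasimhan (HN) filtration, with semistable factors of decreasing phase.

For regular Z, let 𝒮(Z) be the set of stability conditions with charge Z on the categories 𝒟_w, as w ranges over NC. We call w the *weight*.

Every semistable object is a sum of indecomposable ones, and these have finitely many classes. So the phases are discrete, and |Z| is bounded below on nonzero semistable objects. Hence the heart 𝒫((0,1]) has finite length, as does 𝒫(I) for every interval I of length less than 1. In particular, σ ∈ 𝒮(Z) is determined by its *stable* objects, the simple objects of the 𝒫(φ), together with their phases. Stable objects are indecomposable.

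The *level* of a stable object E is

$$\ell(E)=\varphi(E)-\varphi_0(E).$$

It is invariant under shift. The *shadow* of σ is the union of the intervals (ℓ(E),ℓ(E)+1). A **block** is an element of 𝒮(Z) with nonempty connected shadow. Thus a block is specified by a finite list of positive roots and their levels.

**Lemma 5.** Let Z be regular.

- **(i)** If E and E′ are stable for σ and ℓ(E′) ≥ ℓ(E)+1, then Hom^•(E′,E) = 0.
- **(ii)** Let σ₁,σ₂ ∈ 𝒮(Z) have weights u,v with uv noncrossing. Suppose every level of σ₂ exceeds every level of σ₁ by at least 1. Then there is σ₁∗σ₂ ∈ 𝒮(Z), of weight uv, whose stable objects and phases are those of σ₁ and σ₂ together.
- **(iii)** Suppose the stable objects of σ are divided into *low* and *high* ones, with every high level exceeding every low level by at least 1. Then σ = σ₁∗σ₂, where the stable objects of σ₁ are the low ones.

Part (ii) is a form of the gluing of Collins and Polishchuk [CP]. We include a proof.

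*Proof.* (i) A nonzero map E′ → E forces φ(E) ≥ φ(E′). Then (9) gives ℓ(E) > ℓ(E′) − 1. The same applies to all shifts.

(ii) Let E be σ₁-stable and E′ be σ₂-stable. By (9), Hom(E,E′) ≠ 0 implies φ(E′) − φ(E) > 1. By (D1) there are no maps in the other direction. Put 𝒫(φ) = 𝒫₁(φ) ⊕ 𝒫₂(φ). Only the existence of HN filtrations needs proof.

Each X ∈ 𝒟_{uv} lies in a triangle X₂ → X → X₁ with X₂ ∈ 𝒟_v and X₁ ∈ 𝒟_u. Concatenate the HN filtrations of X₂ and X₁. Suppose a factor B ∈ 𝒫₂(φ′) immediately precedes a factor B′ ∈ 𝒫₁(φ), with φ′ ≤ φ. Then Hom(B′,B[1]) = 0, so their extension splits and they can be exchanged. Sorting the factors in this way and merging equal phases gives an HN filtration.

(iii) The simple objects of the heart 𝒫((0,1]) are stable. By (i), Ext¹(high, low) = 0. So every object of the heart has a subobject with only high composition factors, such that the quotient has only low composition factors.

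Again by (i), a low stable object has no high simple subobject, and a high stable object has no low simple quotient. Hence the composition factors of a stable object in the heart are all of its own kind.

The objects whose cohomology with respect to this heart has only low composition factors form a thick subcategory. By the previous paragraph, these are exactly the objects all of whose stable factors are low. So σ restricts to this subcategory. The same holds for high objects. The two subcategories generate the whole category, and (i), (D1) and (ii) finish the proof. ∎

By Lemma 5, **𝒮(Z) is in bijection with the finite sets of blocks that have disjoint shadows and a noncrossing product of weights.**

**Lemma 6.** The shadow of a block whose weight has rank k has length at most 2k.

*Proof.* Choose a stable object E₁ of least level. Given E_i, choose E_{i+1} of least level subject to ℓ(E_{i+1}) ≥ ℓ(E_i)+1, for as long as this is possible. By Lemma 5(i) the E_i form an exceptional sequence, so there are at most k of them. Every level lies in some [ℓ(E_i),ℓ(E_i)+1). Hence the intervals (ℓ(E_i),ℓ(E_i)+2) cover the shadow. ∎

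**The charge Z₁.** Here all levels are even integers, so a block has a single level 2k. Its semistable objects are then semistable for σ₀, with phases raised by 2k. By uniqueness of HN filtrations, the block is the restriction of σ₀ to 𝒟_w with all phases raised by 2k. Thus

$$\mathcal S(Z_1)\cong\{\text{finitely supported sequences }(x_k)_{k\in\mathbb Z}\text{ in NC with noncrossing product}\}.\tag{10}$$

### 6.3 The rational model

Let 𝔅 be the set of blocks of 𝒮(Z_b). Define two operations on it.

- R adds 2 to every phase.
- F transports a stability condition by τ⁻¹ and adds 2b/h to every phase.

Both preserve the charge Z_b, and they commute. Since τ^{−h}E ≅ E[2], the operation F^h adds 2b−2 to the phase of each stable object. So F^h = R^{b−1}.

The operation R raises levels by 2, and F raises them by 2(b−1)/h. Define I(β) to be the shadow of β scaled by 1/(2(b−1)). Levels lie in (1/h)ℤ. With (D1) and Lemma 6, this shows that 𝔅 is a block system with ε = 1/(2h(b−1)).

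**Definition.** For b > nh, set Park(W,b) = Park(𝔅) and NC(W,b) = NC(𝔅).

By (10), when b = mh+1 this construction recovers the Fuss objects of Section 2, up to a translation.

Lemma 6 gives |I(β)| ≤ rk w(β)/(b−1). So **(S) holds when b > nh**. This is the only use of that bound.

**Proposition 7.** The block system 𝔅 satisfies (Z).

*Proof.* Fix g dividing gcd(b−1,h). The operation κ = κ_g transports by τ^{−h/g} and adds 2/g to all phases. It therefore acts on 𝒮(Z) for every regular Z in the vector space

$$\{Z:\ Z\circ\tau^{-h/g}=e^{2\pi i/g}Z\}.$$

This space contains Z₁ and Z_b, because b ≡ 1 (mod g). Its regular elements form the complement of finitely many complex hyperplanes. Join Z₁ to Z_b by a path Z^t of regular elements, for 0 ≤ t ≤ 1.

*Deformation.* The distance between two stability conditions on one category is the supremum of the differences between the phase of a semistable object for one and the phases of its HN factors for the other. We use Bridgeland's deformation theorem [Br, Theorem 7.1 and §6]. Under our finite length conditions it says the following. If 0 < η < 1/10 and

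$$|Z'(E)-Z(E)|<\sin(\pi\eta)\,|Z(E)|$$

for all σ-semistable E, then there is a unique stability condition with charge Z′ at distance less than η from σ.

It suffices to check this inequality on the finitely many classes of indecomposables. So each σ ∈ 𝒮(Z₁) extends to a unique continuous family σ^t ∈ 𝒮(Z^t), and the distance from σ to σ^t is bounded independently of σ and t. We obtain a weight-preserving bijection Φ: 𝒮(Z₁) → 𝒮(Z_b). By uniqueness it commutes with R and κ.

If E is σ^t-stable, its first σ-stable factor has a nonzero map to E. By (9), there is therefore a constant C such that

$$\text{every level of }\sigma^t\text{ is within }C\text{ of a level of }\sigma,\text{ and conversely.}\tag{11}$$

Suppose σ = σ₁∗σ₂, with a gap of at least 2C+1 between the levels of the two factors. By (11), σ₁^t∗σ₂^t is defined for all t. It is continuous in t, since its semistable objects are the direct sums of those of its factors. By uniqueness,

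$$\Phi(\sigma_1*\sigma_2)=\Phi(\sigma_1)*\Phi(\sigma_2).\tag{12}$$

*Counting.* By Lemma 5, G(0,m/(b−1)) is the sum of the weights of the κ-fixed elements of 𝒮(Z_b) with all levels in [0,2m−1]. Under (10), the κ-fixed elements of 𝒮(Z₁) are the sequences x = (x_k) with entries in NC_g. Each has at most n nontrivial entries.

Fix an integer M > C and let m > 2(n+1)M. Let j and j′ be the least integers ≥ M such that

$$x_{j-M+1}=\dots=x_j=1,\qquad x_{m-j'}=\dots=x_{m-j'+M-1}=1.$$

Both are at most (n+1)M. Split x into a *head* (k ≤ j), a *middle* (j < k < m−j′) and a *tail* (k ≥ m−j′). By (12), Φ acts on the three parts separately. By (11), all levels of Φ(x) lie in [0,2m−1] exactly when

- all levels of Φ(head) are at least 0, and
- all levels of Φ(tail) are at most 2m−1.

By (11) again, only finitely many heads satisfy the first condition, and they do not depend on m. Since Φ commutes with R, the tails satisfying the second condition are the translates by m of a fixed finite set. The head determines j and the tail determines j′. The middle is subject only to the noncrossing condition, which multiplication in A_g imposes. Therefore

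$$G\Big(0,\frac m{b-1}\Big)=\sum_{\text{heads, tails}}w(\text{head})\;\zeta_g^{\,m-j-j'-1}\;w(\text{tail}).$$

Since ζ_g is central, (Z) follows. ∎

## 7. Proof of Theorem 2

**(a)** For b ≡ 1 (mod h), use Theorem 1 and Lemma 3. In the other cases, apply Theorem 4 to the block systems of Sections 5 and 6.

**(b)** By (a), Lemma 3 and Burnside's theorem, only existence remains. In our cases V is isomorphic to its Galois twist by ω ↦ ω^b. Gordon and Griffeth [GG, Theorem 2.11 and §2.18] then provide an equivariant Θ of degree b, with Θ⁻¹(0) = {0}, whose components are killed by the Dunkl operators at parameter b/h. That is,

$$D\Theta(x)\,y=\frac bh\sum_{\alpha>0}\frac{\alpha(\Theta(x))}{\alpha(x)}\,\alpha(y)\,\alpha^\vee .$$

We check nondegeneracy by the argument of Etingof [ARR, §12]. Let Θ(x) = x, and recall that ∑_{α>0} α(y)α^∨ = hy. The derivative DΘ(x) commutes with the stabilizer W_x. On V^{W_x}, the formula shows that it is the scalar b. On the reflection representation of an irreducible factor of W_x with Coxeter number h′, it is a scalar λ satisfying

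$$\lambda=b+\frac{bh'}{h}(\lambda-1).$$

Since b ≠ 1, we have λ ≠ 1. So Θ is a parking map.

**(c)** Solomon's formula [So] states that

$$\frac1{|W|}\sum_{w\in W}\frac{\det(1-tw)}{\det(1-qw)}=\prod_i\frac{1-tq^{d_i-1}}{1-q^{d_i}}.$$

Put t = q^b and let q → ξ ∈ μ_{b−1}. The summand tends to b^{dim ker(1−ξw)}. By (a), this is the number of fixed points of (w,ξ) on Park(W,b). Its average over W is the number of W-orbits fixed by ξ. The right side tends to Cat_b(W;ξ).

**(d)** Put N = nh/2. Replacing t by 1/t in Solomon's formula and using the symmetry of the exponents gives

$$\frac1{|W|}\sum_{w\in W}\det(w)\,\frac{\det(1-q^bw)}{\det(1-qw)}=q^N\,\mathrm{Cat}_{b-h}(W;q).$$

At q = ξ, the left side is the trace of ξ on the sign component of the permutation module of V^Θ. Nontrivial stabilizers contain reflections, so only free W-orbits contribute. These correspond to the homogeneous elements of NC(W,b).

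A free orbit with ξx = wx contributes det w. Evaluating the product of the positive roots at ξx = wx shows that det w = ξ^N. Dividing by ξ^N proves (d). ∎

### Comparison with type A

Let W = S_a, and let b > a be as in Theorem 2. By part (b) and [BR, Theorem 6.4], Park(W,b) is isomorphic to the set of rational noncrossing parking functions of Bodnar and Rhoades. Taking S_a-orbits gives a rotation-equivariant bijection NC(W,b) → NC(a,b). Comparing stabilizers shows that it takes the cycle type of π_θ to the multiset of block ranks in the sense of [BR].
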